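\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\AAA}{{\mathfrak A}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\sQ}{{\mathsf Q}}
\newcommand{\sfb}{{\mathsf b}}
\newcommand{\sft}{{\mathsf t}}
\newcommand{\sfm}{{\mathsf m}}
\newcommand{\wB}{\widetilde B}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Imag}{Im}
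\DeclareMathOperator{\Real}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{On the far dissipation range for solutions\\
of randomly forced Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the decay of Fourier coefficients for the 2D and 3D
Navier--Stokes equations on the torus, driven by a white noise that
acts on finitely many modes. Regular solutions are known to be
analytic in space, so the decay is at least exponential. We prove that
almost surely it is not faster: the solution has complex
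singularities, and its energy beyond the wave number~$N$ lies between
two exponentials of~$N$. In the 2D case, when a fixed set of low modes
is forced, we show that the mean value of this energy is
$\exp(-N^{4/5+o(1)})$ and that the small scales are unboundedly
intermittent. The results hold for every viscosity.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}
\label{s0}
A viscous incompressible fluid on the torus $\T^d=\R^d/2\pi\Z^d$,
$d=2,3$, stirred at large scales by a random force, is described by
the system
\begin{equation} \label{0.1}
\dot u+(u\cdot\nabla)u-\nu\Delta u+\nabla P
=\sum_{\alpha=1}^m\dot\beta_\alpha(t)e_\alpha(x),\quad \diver u=0.
\end{equation}
Here $\nu>0$, the~$\beta_\alpha$ are independent Brownian motions, and
the~$e_\alpha$ are trigonometric polynomials forming a saturating set
(Condition~(S) in Section~\ref{s1.1}). For $d=2$, four modes suffice.
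Mattingly and Pardoux~\cite{MP} and Agrachev, Kuksin, Sarychev and
Shirikyan~\cite{AKSS} proved for $d=2$ that all finite-dimensional
projections of~$u(t)$ have densities. Thus the nonlinearity carries
the noise to every Fourier mode. We ask how much it carries.

Let $\sQ_N$ be the projection to the modes with $|k|>N$, and let
\begin{equation} \label{0.2}
\rho(u)=\liminf_{|k|\to\infty}\,|k|^{-1}\log|u_k|^{-1},
\end{equation}
where $u_k$ are the Fourier coefficients of~$u$. This is the
largest~$\rho$ for which~$u$ extends holomorphically to
$\{|\Imag x|<\rho\}$. Our first result (Theorem~\ref{t3.1}) is that,
for any initial state and any $t>0$, the radius $\rho=\rho(u(t))$ is
almost surely \emph{finite}, and
\begin{equation} \label{0.3}
e^{-(2\rho+o(1))N}\le\|\sQ_Nu(t)\|_{L^2}\le e^{-(\rho-o(1))N}
\quad\mbox{as $N\to\infty$}.
\end{equation}
For $d=3$, this holds on the event that the solution is regular at
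time~$t$. Our second result (Theorem~\ref{t3.4}) concerns $d=2$ and a
noise that acts on all modes with $|k|\le N_0$, where~$N_0$ is an
absolute constant. In this case,
\begin{equation} \label{0.4}
\E\,\|\sQ_Nu(t)\|_{L^2}^2=\exp\bigl(-N^{4/5+o(1)}\bigr),\qquad
\frac{\E\,\|\sQ_Nu(t)\|_{L^2}^4}{(\E\,\|\sQ_Nu(t)\|_{L^2}^2)^2}
=\exp\bigl(N^{4/5+o(1)}\bigr).
\end{equation}
Both results apply to stationary solutions.

The form of the spectrum at very high wave numbers is an old question
in turbulence. Decay of the form $\exp(-cN^\theta)$ was proposed with
$\theta=2$ by Townsend~\cite{Tow}, with $\theta=4/3$ by
Pao~\cite{Pao}, and with $\theta=1$ by Kraichnan~\cite{Kr59}.
Kraichnan also predicted that intermittency grows without bound at
small scales, whatever the Reynolds number~\cite{Kr67}, and Frisch and
Morf~\cite{FM} explained this by fluctuations of complex
singularities. Rigorous work has produced upper bounds: analyticity
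was established for deterministic forces in~\cite{FT,DT,Kuk} and for
random ones in~\cite{BKL,Mat,Shi}. Complex singularities are
understood for the Burgers equation~\cite{PS}, and certain
complex-valued solutions of the 3D Navier--Stokes system blow
up~\cite{LS}. For real flows, their existence has, to the best of our
knowledge, rested on heuristic and numerical evidence; see the
discussion in~\cite{BFPRT}, where it is proved that solutions do
become entire if the dissipation grows exponentially with~$|k|$. We
know of no earlier exponential lower bound for the spectrum
of~\eqref{0.1}.

Our starting point is the Wiman--Valiron method~\cite{Hay}, which
Wittich used to exclude entire solutions of algebraic differential
equations~\cite{Wit}: far in the complex domain, nothing can balance a
quadratic term. This argument fails for~\eqref{0.1}, because an entire
function resembles a plane wave near its maximum, and the nonlinearity
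vanishes on plane waves. We use the noise to replace the nonlinearity
by a Lie bracket that does not have this defect. The required
probabilistic estimate belongs to the same family as those of Kusuoka
and Stroock~\cite{KS} and Hairer and Mattingly~\cite{HM11}, but it
holds at a prescribed time and loses no fixed power. The upper bound
for the mean in~\eqref{0.4} uses Kukavica's method~\cite{Kuk}.

Three limitations should be mentioned. We do not prove that the
factor~$2$ in~\eqref{0.3} can be removed, we do not follow the
dependence on~$\nu$, and, in contrast to~\cite{AKSS}, we use the
Gaussian nature of the noise.

Section~\ref{s1} introduces polynomial functionals of the solution and
computes the bracket. In Section~\ref{s2}, we prove two general
estimates, one probabilistic and one deterministic. The main theorems
are derived from them in Section~\ref{s3}. The Appendix contains three
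auxiliary results on 2D flows.

\subsection*{Notation}
The measure on~$\T^d$ is normalised. We write $\|\cdot\|$ for the
$L^2$-norm and $\|\cdot\|_\gamma$ for the $L^\gamma$-norm. The product
$a\cdot b$ in~$\IC^d$ is bilinear, and
$\pi_kb=b-\frac{k\cdot b}{k\cdot k}\,k$, with $\pi_0=0$. Positive
constants $C,c$ may change from line to line and may depend on~$\nu$
and~$\{e_\alpha\}$.

\smallskip\noindent
$H$ is the space of real divergence-free fields
$u=\sum_{k\ne0}u_ke^{ik\cdot x}$ in~$L^2$.

\noindent
$V=H\cap H^1$, with the norm $\|u\|_V=\|\nabla u\|$.

\noindent
$\sP_N$ is the projection in~$H$ to the modes $|k|\le N$, and
$\sQ_N=I-\sP_N$.

\noindent
$\GG_R$ is the set of $u\in H$ such that $\sum_k|u_k|e^{|k|/R}\le R$.

\section{Polynomial functionals of solutions}
\label{s1}
\subsection{Setting and examples}
\label{s1.1}
Let $L=-\Delta$, let~$\Pi$ be the Leray projection, and let
$$
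\wB(u,v)=\Pi\bigl((u\cdot\nabla)v+(v\cdot\nabla)u\bigr),\qquad
B(u)=\tfrac12\wB(u,u).
$$
We write~\eqref{0.1} as
\begin{equation} \label{1.1}
du+(\nu Lu+B(u))\,dt=d\zeta,\qquad
\zeta(t)=\sum_{\alpha=1}^m\beta_\alpha(t)e_\alpha,
\end{equation}
where $e_\alpha\in H$ are linearly independent trigonometric
polynomials, and $(\beta_\alpha)$ is a standard Brownian motion
in~$\R^m$ with respect to a filtration~$\FF_t$ satisfying the usual
conditions.

\begin{definition}
A \emph{solution} is an adapted process $u(t)$, $t\ge0$, with weakly
continuous trajectories in~$H$, that satisfies each Fourier component
of~\eqref{1.1}. A time $t>0$ is \emph{regular} for a trajectory if the
latter is bounded in~$V$ on some interval $[t-\sigma,t]$, $\sigma>0$.
\end{definition}

For $d=2$, we always deal with the usual unique solution, for which
all positive times are regular. For $d=3$, one may take a martingale
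solution of Leray type, which is regular at almost every time;
see~\cite{FR}. We need the following form of the Foias--Temam
theorem~\cite{FT}.

\begin{proposition} \label{p1.2}
If $t$ is regular for a trajectory, then there are $\sigma,R>0$ such
that $u(s)\in\GG_R$ for $t-\sigma\le s\le t$.
\end{proposition}

The proof in~\cite{FT} applies to $u-\zeta$, since~$\zeta$ is a
trigonometric polynomial with continuous coefficients. Namely, the
function $y=\|e^{(s-s_0)\sqrt L}(u-\zeta)\|_V^2$ satisfies
$\dot y\le C(1+y)^3$, and hence stays bounded for a time that does not
depend on the starting point~$s_0$ in the interval of regularity.

Let $E_0$ be the span of $e_1,\dots,e_m$, and let $E_{n+1}$ be the
span of~$E_n$ and $\wB(E_n,E_n)$. We assume throughout that the noise
is saturating:
\begin{itemize}
\item[\bf(S)] Every trigonometric polynomial in~$H$ belongs to one of
the spaces~$E_n$.
\end{itemize}

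\begin{example}
Let $E_0$ consist of all fields with spectrum in a finite symmetric
set $\mathcal K\subset\Z^d\setminus\{0\}$. For $d=2$, Condition~(S)
holds if~$\mathcal K$ generates~$\Z^2$ and contains two vectors of
different lengths~\cite{HM06,AS}, for instance if
$\mathcal K=\{\pm(1,0),\pm(1,1)\}$. For $d=3$, it holds
if~$\mathcal K$ contains the standard basis~\cite{Rom}.
\end{example}

\subsection{The algebra of brackets}
\label{s1.2}
For an integer $D\ge1$, let $\PP_D$ be the space of functionals
$$
F(u)=\sum_{n=0}^D\ \sum_{k_1,\dots,k_n}
F_{k_1\dots k_n}(u_{k_1},\dots,u_{k_n}),
$$
defined for smooth $u\in H$, where $F_{k_1\dots k_n}$ is an $n$-linear
form on~$\IC^d$ of norm at most $M(1+|k_1|+\dots+|k_n|)^{2D}$. The
infimum of such~$M$ is denoted by~$|F|_D$. Let~$\p_Y$ be the
derivative along a vector field $Y=Y(u)$, extended to complex~$Y$ by
linearity. We set $\p_\alpha=\p_{e_\alpha}$ and introduce the
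generator
$$
\LL=\tfrac12\sum_\alpha\p_\alpha^2-\p_{\nu Lu+B(u)}.
$$

\begin{lemma} \label{l1.4}
The operators $\p_\alpha$ and~$\LL$ map $\PP_D$ to~$\PP_{D+1}$ with
norm at most~$C^D$. Moreover, $|F(u)|\le(CDR)^{3D}|F|_D$ for
$u\in\GG_R$ and $R\ge1$.
\end{lemma}

\begin{proof}
The operator~$\p_\alpha$ fixes one of at most~$D$ arguments at one of
finitely many frequencies~$l$, which costs a factor $CD(1+|l|)^{2D}$.
The operator~$\p_{Lu}$ multiplies the form by $\sum|k_i|^2$. The
operator~$\p_{B(u)}$ replaces an argument~$u_k$ by
$i\sum_{j+j'=k}(u_j\cdot j')\pi_ku_{j'}$, and $|k|\le|j|+|j'|$. This
proves the first assertion. The second follows from
$(1+x)^{2D}e^{-x/R}\le e(2DR)^{2D}$ for $x\ge0$.
\end{proof}

In particular, It\^o's formula applies to $F(u(t))$, term by term, as
long as the solution stays in a set~$\GG_R$.

Let $\AAA$ be the complex associative algebra generated by the
operators $\ad_\LL^a\p_\alpha$, $a\ge0$, where
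$\ad_\LL\cA=\LL\cA-\cA\LL$. By the Leibniz rule, it is invariant
under~$\ad_\LL$. For a complex divergence-free trigonometric
polynomial~$e$ with zero mean, we set
$$
Z_e(u)=\wB\bigl(u,\wB(u,e)\bigr)-\wB\bigl(B(u),e\bigr).
$$

\begin{lemma} \label{l1.5}
For any such~$e$, the operators $\p_e$ and $\ad_\LL^2\p_e$ belong
to~$\AAA$. If~$F$ is linear, then
\begin{equation} \label{1.2}
(\ad_\LL^2\p_e)F(u)=F\bigl(Z_e(u)+\nu L\wB(u,e)-\nu\wB(Lu,e)
+\nu\wB(u,Le)+\nu^2L^2e\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We have $\ad_\LL\p_e=\p_Y$ with $Y=\nu Le+\wB(u,e)$. Hence
$[\p_{e'},\ad_\LL\p_e]=\p_{\wB(e',e)}$, and the first assertion
follows from~(S). For linear~$F$, the functional $\p_YF=F(Y)$ is
affine, so that
$$
[\LL,\p_Y]F=F\bigl(-\wB(\nu Lu+B(u),e)+\nu LY+\wB(u,Y)\bigr).
$$
This is~\eqref{1.2}.
\end{proof}

\subsection{A quadratic form that does not vanish on plane waves}
\label{s1.3}
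We fix a finite family of pairs $(l,h)$ of orthogonal integer vectors.
For $d=2$, we take $l=(1,0)$ or~$(1,1)$ and $h=l^\bot=(-l_2,l_1)$. For
$d=3$, we take all ordered pairs of distinct vectors of the standard
basis. For $q\ne0$, let $W_q(u)$ be the collection of the vectors
\begin{equation} \label{1.3}
-2\bigl(Z_{he^{il\cdot x}}(u)\bigr)_{q+l}
-2\bigl(Z_{he^{-il\cdot x}}(u)\bigr)_{q-l}
\end{equation}
corresponding to these pairs.

\begin{proposition} \label{p1.6}
We have $W_q(u)=\sum_{j+k=q}M(j,k)(u_j,u_k)$, where $M(j,k)$ are
bilinear maps on~$\IC^d$ with $|M(j,k)|\le C(|j|+|k|)^2$. Moreover,
there are $\e_0,c_0,C>0$ such that the following holds for every
$k_*\in\Z^d$ with $|k_*|\ge C$.
\begin{itemize}
\item[\bf(i)] $M$ extends to a holomorphic function, bounded by~$C$, on
the polydisc in~$\IC^{2d}$ of radius $\e_0|k_*|$ centred at
$(k_*,k_*)$.
\item[\bf(ii)] $|M(k_*,k_*)(b,b)|\ge c_0|\pi_{k_*}b|^2$ for all
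$b\in\IC^d$.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Step~1}. Fix a pair $(l,h)$ and set
\begin{align*}
\sfb(j,k)(a,b)&=\pi_{j+k}\bigl[(\pi_ja\cdot k)\pi_kb+(\pi_kb\cdot j)\pi_ja\bigr],\\
\sft(l,k)b&=\pi_{k+l}\bigl[(h\cdot k)\pi_kb+(\pi_kb\cdot l)h\bigr].
\end{align*}
Then $i\sfb$ and $i\sft$ are the symbols of~$\wB$ and
$\wB(\cdot,he^{il\cdot x})$. Therefore the symmetric symbol
of~\eqref{1.3} is $\sfm(l,j,k)+\sfm(-l,j,k)$, where
\begin{align*}
\sfm(l,j,k)(a,b)={}&\sfb(j,k+l)\bigl(a,\sft(l,k)b\bigr)
+\sfb(j+l,k)\bigl(\sft(l,j)a,b\bigr)\\
&-\sft(l,j+k)\,\sfb(j,k)(a,b).
\end{align*}
This gives the representation of~$W_q$ and the first bound.

Keep~$h$ fixed and regard~$\sfm$ as a rational function of $(l,j,k)$.
It is homogeneous of degree~$2$ and holomorphic near the compact set
$\{(0,\kappa,\kappa):\kappa\in\R^d,|\kappa|=1\}$. Since
$\sft(0,k)=(h\cdot k)\pi_k$, we have
$$
\sfm(0,j,k)=\bigl(h\cdot k+h\cdot j-h\cdot(j+k)\bigr)\sfb(j,k)=0.
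$$
Hence the part of~$\sfm$ that is even in~$l$ is $O(|l|^2)$ near that
set. Rescaling by~$|k_*|$, we obtain~(i).

\smallskip
{\it Step~2}. In proving~(ii), we write $k=k_*$, $\kappa=k/|k|$ and may
assume that $b\cdot k=0$. Then
$$
b':=\sft(l,k)b=(h\cdot k)b+(b\cdot l)z,\qquad
z=h-2(h\cdot k)\frac{k+l}{|k+l|^2}.
$$
Since $\sfb(k,k)=0$ and $b'\cdot k=-b'\cdot l$, we get
\begin{align*}
\sfm(l,k,k)(b,b)&=2\pi_{2k+l}\bigl[(b\cdot l)b'-(b'\cdot l)b\bigr]
=2(b\cdot l)\,\pi_{2k+l}\bigl[(b\cdot l)z-(z\cdot l)b\bigr]\\
&=2\sigma_{l,h}+O(|b|^2/|k|),
\end{align*}
where
$$
\sigma_{l,h}=(b\cdot l)\bigl[(b\cdot l)\pi_\kappa h
+2(h\cdot\kappa)(\kappa\cdot l)\,b\bigr].
$$
This expression is even in~$l$. By compactness, it suffices to show
that the vectors~$\sigma_{l,h}$ cannot all vanish when $b\ne0$.

If $d=2$, we may take $b=\kappa^\bot$, and then
$\sigma_{l,h}=-(\kappa^\bot\cdot l)^2(\kappa\cdot l)\kappa^\bot$. This
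vanishes only if~$\kappa$ is parallel or orthogonal to~$l$, which
cannot happen for both $l=(1,0)$ and $l=(1,1)$. If $d=3$, choose a
basis vector~$l$ with $b\cdot l\ne0$. The map $h\mapsto\sigma_{l,h}$
is linear, and its value on a unit vector~$h$ orthogonal to~$l$
and~$\kappa$ is $(b\cdot l)^2h\ne0$. Hence it is non-zero on one of
the two other basis vectors.
\end{proof}

\section{Lower bounds for Fourier coefficients}
\label{s2}
\subsection{Statement of the results}
\label{s2.1}
For an integer $p\ge1$ and a solution~$u$, we set
$$
\tau_p=e^{-2p^5},\qquad
\Omega_p(t)=\bigl\{u(s)\in\GG_{e^p}\mbox{ for }t-\tau_p\le s\le t\bigr\}.
$$
The first theorem says that a Fourier coefficient is unlikely to be
much smaller than its derivatives along the brackets.

\begin{theorem} \label{t2.1}
For any $\cA\in\AAA$ there is $C>0$ such that, if $p\ge C$,
$t\ge\tau_p$, and $|F|_1\le1$, then any solution satisfies
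$$
\IP\Bigl(\Omega_p(t)\cap\bigl\{|\cA F(u(t))|>
e^{Cp^5}\bigl(|F(u(t))|+e^{-p^6}\bigr)\bigr\}
\Bigm|\FF_{t-\tau_p}\Bigr)\le e^{-p^4}.
$$
\end{theorem}

Given a constant~$C_*$, consider the following property of a smooth
field $u\in H$:
\begin{itemize}
\item[\bf(I$_p$)]
$\displaystyle|W_q(u)|\le e^{C_*p^5}
\Bigl(\,\max_{|k-q|\le2}|u_k|+e^{-p^6}\Bigr)$ \ for $0<|q|\le e^p$.
\end{itemize}

\begin{corollary} \label{c2.2}
There is $C_*>0$ such that, for $p\ge C_*$ and $t\ge\tau_p$,
$$
\IP\bigl(\Omega_p(t)\cap\{\mbox{\rm(I$_p$) fails for }u(t)\}
\bigm|\FF_{t-\tau_p}\bigr)\le e^{-p^3}.
$$
\end{corollary}

\begin{proof}
Apply Theorem~\ref{t2.1} with $\cA=\ad_\LL^2\p_e$,
$e=he^{\pm il\cdot x}$, taking for~$F$ the components of~$u_{q\pm l}$.
In~\eqref{1.2}, the terms linear in~$u$ contribute at most
$C|q|^3|u_q|$, and the constant term contributes nothing since
$q\ne0$. There are at most $Ce^{3p}$ exceptional events.
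\end{proof}

From now on, $C_*$ is this constant. The second theorem is
deterministic. It says that, under~(I$_p$), one coefficient that is
not too small forces an exponential lower bound at all higher wave
numbers. Let
$$
\varphi(s)=s+1-(1+s)^{9/10},\quad s\ge0.
$$
This function is convex, $\varphi(0)=0$, $\frac1{10}\le\varphi'\le1$,
and $\varphi(s)/s\to1$ as $s\to\infty$.

\begin{theorem} \label{t2.3}
There is $n_0$ with the following property. Let $n\ge n_0$ and
$\Lambda\ge(\log n)^7$, and let $u\in H$ be a smooth field with
$\|Lu\|\le e^\Lambda$ that satisfies {\rm(I$_p$)} for all
$p\ge\Lambda^{1/6}$. Suppose that, for some $k_0\in\Z^d$,
\begin{equation} \label{2.1}
\log|u_{k_0}|+\Lambda\varphi(|k_0|/n)\ge2\Lambda.
\end{equation}
Then $\|\sQ_Nu\|\ge e^{-2\Lambda N/n}$ for all $N\ge|k_0|$.
\end{theorem}

Note that~\eqref{2.1} holds whenever
\begin{equation} \label{2.2}
|k_0|\ge30n,\qquad|u_{k_0}|\ge e^{-\Lambda}.
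\end{equation}

\subsection{Proof of Theorem~\ref{t2.1}}
\label{s2.2}
We write $\tau=\tau_p$, shift time so that $[t-\tau,t]$ becomes
$[0,\tau]$, and condition on the past. Thus $v=u(0)$ is fixed, and we
may assume that $v\in\GG_{e^p}$. In this proof, $\|\cdot\|_{L^2}$ of a
random variable refers to the conditional probability.

\smallskip
{\it Step~1: Taylor expansion}. For $G\in\PP_D$ and
$\boldsymbol\alpha=(\alpha_1,\dots,\alpha_n)$, consider the formal
power series
\begin{equation} \label{2.3}
\bigl(e^{t_1\LL}\p_{\alpha_1}e^{(t_2-t_1)\LL}\cdots
\p_{\alpha_n}e^{(\tau-t_n)\LL}G\bigr)(v)
\end{equation}
in the variables $t_1,\dots,t_n,\tau$. For $r\le p$, let
$f^r_{\boldsymbol\alpha}[G]$ be the sum of its terms of degree less
than $r-n$, and set
$$
\TT_rG=\sum_{n=0}^{r-1}\sum_{\boldsymbol\alpha}\int_{\Delta_n}
f^r_{\boldsymbol\alpha}[G]\,
d\beta_{\alpha_1}(t_1)\cdots d\beta_{\alpha_n}(t_n),
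$$
where $\Delta_n=\{0\le t_1\le\dots\le t_n\le\tau\}$. By orthogonality,
\begin{equation} \label{2.4}
\|\TT_rG\|_{L^2}^2=\sum_{n,\boldsymbol\alpha}
\|f^r_{\boldsymbol\alpha}[G]\|_{L^2(\Delta_n)}^2.
\end{equation}

Let $\theta$ be the exit time of~$u$ from~$\GG_{e^p}$. Iterating
It\^o's formula~$r$ times on~$[0,\theta]$, we obtain
\begin{equation} \label{2.5}
G(u(\tau))=\TT_rG+\RR_rG\quad\mbox{on $\{\theta\ge\tau\}$}.
\end{equation}
Indeed, $\TT_rG$ collects the words of length less than~$r$ in the
letters $\LL,\p_1,\dots,\p_m$. The remainder is a sum of $(m+1)^r$
iterated integrals of order~$r$. Their innermost integrands are
$1_{s\le\theta}\,(wG)(u(s))$, where~$w$ is a word of length~$r$. By
Lemma~\ref{l1.4}, these are bounded by $e^{Cp^2}|G|_D$ with $C=C(D)$.
Each integration gains at least a factor~$\tau^{1/2}$ in~$L^2$, whence
\begin{equation} \label{2.6}
\|\RR_rG\|_{L^2}\le e^{Cp^2}\tau^{r/2}|G|_D.
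\end{equation}

\smallskip
{\it Step~2: brackets as traces of kernels}. Write the
series~\eqref{2.3} for the multi-index $(\boldsymbol\alpha,\alpha)$.
Differentiating it in~$t_{n+1}$ replaces~$\p_\alpha$ by
$\ad_\LL\p_\alpha$ and lowers the degree by one. Hence
\begin{equation} \label{2.7}
f^{r-a-1}_{\boldsymbol\alpha}\bigl[(\ad_\LL^a\p_\alpha)G\bigr]
=\p_{t_{n+1}}^af^r_{(\boldsymbol\alpha,\alpha)}[G]\Big|_{t_{n+1}=\tau}.
\end{equation}
If~$f$ is a polynomial of degree at most~$p$ in $n+1\le p$ variables,
then
\begin{equation} \label{2.8}
\|\p_{t_{n+1}}^af(\cdot,\tau)\|_{L^2(\Delta_n)}
\le e^{Cp^3}\tau^{-a-1/2}\|f\|_{L^2(\Delta_{n+1})}.
\end{equation}
To see this, rescale to $\tau=1$. The simplex~$\Delta_{n+1}$ contains
the product of the intervals $[\frac{i-1}{n+1},\frac i{n+1}]$. The
normalised Legendre polynomials of degree at most~$p$ on these
intervals have coefficients bounded by $(Cp)^{p+1}$. Expanding~$f$ in
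their tensor products, we find that all its coefficients are at most
$e^{Cp^3}\|f\|_{L^2(\Delta_{n+1})}$, and~\eqref{2.8} follows.

Suppose now that $\cA$ is a product of operators
$\ad_\LL^{a_i}\p_{\alpha_i}$, and let $b=\sum(a_i+1)$. Applying
\eqref{2.4}, \eqref{2.7} and~\eqref{2.8} to each factor, we get
\begin{equation} \label{2.9}
\|\TT_{p-b}\,\cA F\|_{L^2}\le e^{Cp^3}\tau^{-b}\|\TT_pF\|_{L^2}.
\end{equation}

\smallskip
{\it Step~3: small values}. The Carbery--Wright
inequality~\cite[Theorem~8]{CW} states that a polynomial~$X$ of degree
at most~$p$ in Gaussian variables satisfies
$$
\IP\bigl\{|X|<\delta\|X\|_{L^2}\bigr\}\le Cp\,\delta^{1/p},
$$
with an absolute constant~$C$. By approximation, this holds for sums
of multiple Wiener integrals of order at most~$p$. In the complex
case, one applies it to the real or the imaginary part. We use it with
$\delta=\tau$, together with Chebyshev's inequality and~\eqref{2.6}.
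Outside an event of probability at most
$Cp\,\tau^{1/p}=Cp\,e^{-2p^4}$, we have
\begin{gather*}
\|\TT_pF\|_{L^2}\le\tau^{-1}|\TT_pF|,\qquad
|\TT_{p-b}\,\cA F|\le\tau^{-1}\|\TT_{p-b}\,\cA F\|_{L^2},\\
|\RR_pF|+|\RR_{p-b}\,\cA F|\le e^{Cp^2}\tau^{p/2-b-1}.
\end{gather*}
In view of~\eqref{2.5} and~\eqref{2.9}, on $\{\theta\ge\tau\}$ these
inequalities imply that
$$
|\cA F(u(\tau))|\le e^{Cp^3}\tau^{-2b-3}
\bigl(|F(u(\tau))|+\tau^{p/2}\bigr).
$$
Since $\tau^{p/2}=e^{-p^6}$, this is the required estimate. A general
element of~$\AAA$ is a finite linear combination of products, and the
sum of the corresponding probabilities is less than~$e^{-p^4}$ for
large~$p$. \qed

\subsection{Proof of Theorem~\ref{t2.3}}
\label{s2.3}
{\it Step~1: the central index}. Fix $N\ge|k_0|$ and set
$\phi(k)=\Lambda\varphi(|k|/n)$. This is a convex function on~$\R^d$.
Let~$k_*$ be a point at which
$$
S=\max_{0<|k|\le N}\bigl(\log|u_k|+\phi(k)\bigr)
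$$
is attained. Since $S\ge2\Lambda$ and $|u_k|\le e^\Lambda$, we have
$\phi(k_*)\ge\Lambda$, and hence $|k_*|\ge n$. We write
$$
K=|k_*|,\quad s=K/n\ge1,\quad G=\Lambda s^{9/10},\quad
y=\nabla\phi(k_*).
$$
Note that $|y|\le\Lambda/n$ and $\log K=o(G)$. Here and below,
$o(\cdot)$ refers to $n\to\infty$ and is uniform in all other
parameters.

Let $\delta(k)=\phi(k)-\phi(k_*)-y\cdot(k-k_*)\ge0$. In the ball
$|k-k_*|\le K/2$, the radial eigenvalue of the Hessian of~$\phi$ is at
least $c\Lambda n^{-2}s^{-11/10}$, and the tangential ones are at
least $c\Lambda/(nK)$. Both are bounded below by~$cG/K^2$. By
convexity, for any $\e\le\frac12$ there is $c=c(\e)>0$ such that
\begin{equation} \label{2.10}
\delta(k)\ge cG\,|k-k_*|/K\quad\mbox{for $|k-k_*|\ge\e K$}.
\end{equation}
Set $a_k=u_ke^{y\cdot(k-k_*)}/|u_{k_*}|$ for $|k|\le N$, and $a_k=0$
otherwise. The choice of~$k_*$ gives
\begin{equation} \label{2.11}
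|a_k|\le e^{-\delta(k)},\qquad|a_{k_*}|=1.
\end{equation}

\smallskip
{\it Step~2: the quadratic form is large}. Let $J$ be the set of
lattice points with $|k-k_*|\le\e K$, and let
$$
g(x)=\sum_{k\in J}a_ke^{i(k-k_*)\cdot x},\qquad
\Gamma(x)=\sum_{j,k\in J}M(j,k)(a_j,a_k)\,e^{i(j+k-2k_*)\cdot x}.
$$
Then $\|g\|_\infty\ge1$. Expanding~$M$ in its Taylor series at
$(k_*,k_*)$, we can write
$$
\Gamma=\sum_{\mu,\mu'}M_{\mu\mu'}\bigl((-i\p)^\mu g,(-i\p)^{\mu'}g\bigr),
\qquad|M_{\mu\mu'}|\le C(\e_0K)^{-|\mu|-|\mu'|},
$$
where we used Proposition~\ref{p1.6}\,(i). Bernstein's inequality gives
$\|\p^\mu g\|_\infty\le(\e K)^{|\mu|}\|g\|_\infty$. Thus, for
$\e\le\e_0/2$,
$$
\|\Gamma-M(k_*,k_*)(g,g)\|_\infty\le C\e\|g\|_\infty^2,
$$
with~$C$ independent of~$\e$. Moreover, $k\cdot a_k=0$ implies that
$k_*\cdot g=i\diver g$, so that
$\|g-\pi_{k_*}g\|_\infty\le d\e\|g\|_\infty$. We now fix a sufficiently
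small~$\e$ and apply Proposition~\ref{p1.6}\,(ii) at a point
where~$|g|$ is maximal. This yields $\|\Gamma\|_\infty\ge c_0/2$.

Hence there is~$q$ such that the terms of~$\Gamma$ with $j+k=q$ add up
to at least~$cK^{-d}$ in norm. It satisfies
$K\le|q|\le\min(2N,3K)$. By~\eqref{2.10} and~\eqref{2.11}, the terms
of $\sum_{j+k=q}M(j,k)(a_j,a_k)$ in which~$j$ or~$k$ is outside~$J$
contribute at most $CK^{d+2}e^{-cG}$. Therefore, for large~$n$,
\begin{equation} \label{2.12}
|W_q(\sP_Nu)|\ge cK^{-d}\,Y,\qquad
Y:=|u_{k_*}|^2e^{-y\cdot(q-2k_*)}.
\end{equation}

\smallskip
{\it Step~3: all other terms are small}. Let
$S'=\log|u_{k_*}|+y\cdot k_*=S+\delta(0)$. Then
$S'\ge2\Lambda+cG$ by~\eqref{2.10}, and $\log Y=2S'-y\cdot q$. It
follows that
\begin{equation} \label{2.13}
Y\ge e^{4\Lambda+cG}e^{-2\Lambda N/n},\qquad Y\ge e^{-3\Lambda s}.
\end{equation}
If $|k|\le N$ and $|k-q|\le2$, then~\eqref{2.11} gives
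\begin{equation} \label{2.14}
|u_k|\le e^{S'-y\cdot k}\le e^{2|y|-S'}\,Y\le e^{-cG}\,Y.
\end{equation}
Suppose that the assertion is false. Then
$\|\sQ_Nu\|\le e^{-4\Lambda-cG}Y$ by~\eqref{2.13}, so the final bound
in~\eqref{2.14} also holds for $|k|>N$. Since $|j|+|k|\le3|j||q|$ when
$j+k=q$, the Cauchy--Schwarz inequality shows that
\begin{equation} \label{2.15}
|W_q(u)-W_q(\sP_Nu)|\le CK^2\|Lu\|\,\|\sQ_Nu\|\le CK^2e^{-cG}\,Y.
\end{equation}

Let $p$ be the least integer with $p^6\ge4\Lambda s$. For large~$n$, we
have $|q|\le e^p$, $e^{-p^6}\le e^{-G}Y$, and
$p^5\le C(\Lambda s)^{5/6}=o(G)$. Substituting \eqref{2.12},
\eqref{2.14} and~\eqref{2.15} into~(I$_p$) and dividing by~$Y$, we
obtain
$$
cK^{-d}\le C\bigl(K^2+e^{C_*p^5}\bigr)e^{-cG}.
$$
This is impossible for large~$n$, because $\log K+p^5=o(G)$. \qed

\section{Applications}
\label{s3}
\subsection{The spectrum of individual solutions}
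\label{s3.1}

\begin{theorem} \label{t3.1}
Let $d=2$ or~$3$, let $\nu>0$, and let Condition~{\rm(S)} hold. Then,
for any solution~$u$ of~\eqref{1.1} and any $t>0$, the following is
true almost surely on the event that~$t$ is regular.
\begin{itemize}
\item[\bf(i)] The radius $\rho=\rho(u(t))$ satisfies $0<\rho<\infty$.
In particular, $u(t)$ is not an entire function of~$x$.
\item[\bf(ii)] For any $\e>0$ and all sufficiently large~$N$,
$$
e^{-(2\rho+\e)N}\le\|\sQ_Nu(t)\|\le e^{-(\rho-\e)N}.
$$
\end{itemize}
\end{theorem}

\begin{proof}
{\it Step~1}. By Proposition~\ref{p1.2}, if~$t$ is regular, then
$\rho>0$ and $\Omega_p(t)$ occurs for all large~$p$.
Corollary~\ref{c2.2} and the Borel--Cantelli lemma show that, almost
surely on this event, $u(t)$ satisfies~(I$_p$) for all $p\ge p_1$,
where~$p_1$ is random.

Next, fix $k\ne0$ and a real unit vector $h\perp k$. Apply
Theorem~\ref{t2.1} with $\cA=\p_{he^{ik\cdot x}}$ and
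$F(u)=h\cdot u_k$. Since $\cA F=1$, the same argument gives
$1\le e^{Cp^5}(|u_k(t)|+e^{-p^6})$ for large~$p$. Hence, almost surely,
$u_k(t)\ne0$ for all $k\ne0$. The rest of the proof is deterministic.

\smallskip
{\it Step~2}. Take $n=n_0$ and any~$k_0$ with $|k_0|\ge30n$. For
sufficiently large~$\Lambda$, condition~\eqref{2.2} and the other
hypotheses of Theorem~\ref{t2.3} hold for~$u(t)$. Therefore
$\rho\le2\Lambda/n<\infty$, which proves~(i).

\smallskip
{\it Step~3}. The upper bound in~(ii) follows from~\eqref{0.2}. For the
lower bound, let $\lambda=\rho+\e/2$ and $\Lambda=\lambda n$. Choose
$n\ge n_0$ so large that~$\Lambda$ exceeds $(\log n)^7$, $p_1^6$ and
$\log\|Lu(t)\|$. As $|k|\to\infty$, we have
$\Lambda\varphi(|k|/n)=\lambda|k|+o(|k|)$. Since $\lambda>\rho$, the
left-hand side of~\eqref{2.1} is unbounded above as a function
of~$k_0$. Thus Theorem~\ref{t2.3} applies, and
$\|\sQ_Nu(t)\|\ge e^{-2\lambda N}$ for large~$N$.
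\end{proof}

Applying the theorem to a stationary solution, we obtain the following
result.

\begin{corollary}
Let $d=2$, let Condition~{\rm(S)} hold, and let~$\mu$ be a stationary
measure for~\eqref{1.1}. Then $\mu$-almost every field has
properties~{\rm(i)} and~{\rm(ii)}.
\end{corollary}

\begin{remark}
Condition~(S) cannot be dropped: if the noise and the initial state
are parallel shear flows, the equation is linear and its solutions are
entire. On the other hand, positivity of~$\nu$ was used only through
Proposition~\ref{p1.2}. Thus Theorem~\ref{t3.1} holds for the randomly
forced Euler equations on the event that the conclusion of that
proposition is true.
\end{remark}

\subsection{The mean spectrum and intermittency}
\label{s3.2}

\begin{theorem} \label{t3.4}
Let $d=2$. There is an absolute integer~$N_0$ such that the following
holds for any $\nu>0$, provided that $E_0\supset\sP_{N_0}H$. Let~$u$ be
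either a stationary solution of~\eqref{1.1} or a solution with a smooth
deterministic initial state, and let $t>0$. Then
\begin{itemize}
\item[\bf(i)] $\IP\{\rho(u(t))\le r\}=\exp\bigl(-r^{-4+o(1)}\bigr)$ as
$r\to0$;
\item[\bf(ii)] $\E\,\|\sQ_Nu(t)\|^2=\exp\bigl(-N^{4/5+o(1)}\bigr)$ as
$N\to\infty$;
\item[\bf(iii)] $\E\,\|\sQ_Nu(t)\|^4\big/\bigl(\E\,\|\sQ_Nu(t)\|^2\bigr)^2
=\exp\bigl(N^{4/5+o(1)}\bigr)$ as $N\to\infty$.
\end{itemize}
\end{theorem}

The exponent has a simple origin. A strain of size~$A$ occurs with
probability about~$e^{-A^2}$ and brings the singularities to the
distance~$A^{-1/2}$. The product $\exp(-A^2-NA^{-1/2})$ is largest
when~$A$ is of order~$N^{2/5}$.

\begin{proof}
We take $N_0\ge2$ from Proposition~\ref{p4.3}; then~(S) holds. Fix
$\e\in(0,\frac1{10})$.

\smallskip
{\it Step~1: upper bound}. Let $R$ be large and $r=R^{-1/2-\e}$. We
apply Propositions~\ref{p4.1} and~\ref{p4.2} with $t_0=t-r^2$. Outside
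an event of probability at most $Ce^{-cR^2}$, we get
\begin{equation} \label{3.1}
\|\sQ_Nu(t)\|\le CR^2\exp\bigl(-\tfrac14R^{-1/2-\e}N\bigr)
\quad\mbox{for all $N$}.
\end{equation}

\smallskip
{\it Step~2: lower bound}. We claim that, for large~$A$, with
probability at least $\frac14\exp(-A^{2+3\e})$,
\begin{equation} \label{3.2}
\|\sQ_Nu(t)\|\ge\exp\bigl(-60A^{-1/2+4\e}N\bigr)
\quad\mbox{for all $N\ge A$}.
\end{equation}
Put
$$
n=\tfrac1{30}A^{1/2-3\e},\quad\Lambda=A^\e,\quad R=A^{12},\quad
r=R^{-1/2-\e},\quad t_0=t-r^2.
$$
Stationary measures are carried by smooth fields, so in either case
$\|\curl u(0)\|_\infty$ is bounded by a constant with probability at
least~$\frac12$. By Proposition~\ref{p4.3}, the event
$$
\Omega'=\bigl\{\|\curl u(t_0)\|_\infty\le3A,\
\|\sQ_{30n}u(t_0)\|\ge A^{-1}\bigr\}\in\FF_{t_0}
$$
has probability at least $\frac12\exp(-A^{2+3\e})$. On~$\Omega'$ we have
$\|\sQ_{A^3}u(t_0)\|\le3A^{-2}$. Hence there is~$k_0$ with
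$30n<|k_0|\le A^3$ and $|u_{k_0}(t_0)|\ge cA^{-4}$.

With conditional probability at least~$\frac34$, we also have
$\|\zeta(s)-\zeta(t_0)\|\le1$ on~$[t_0,t]$. In this case, the energy
estimate for $u-\zeta+\zeta(t_0)$ gives $\|u\|\le CA$ on that interval.
The mode~$k_0$ is not forced, so
$$
|\dot u_{k_0}|\le\nu|k_0|^2\|u\|+|k_0|\,\|u\|^2\le CA^7.
$$
Since $r^2\le A^{-12}$, it follows that
$|u_{k_0}(t)|\ge A^{-5}\ge e^{-\Lambda}$. Moreover,
Proposition~\ref{p4.1} shows that $u(s)\in\GG_{A^{40}}$ and
$\|Lu(s)\|\le A^{40}$ for $s\in[t-r^2/2,t]$. Thus $\Omega_p(t)$ occurs
for all $p\ge\Lambda^{1/6}$.

By Corollary~\ref{c2.2}, after we discard an event of conditional
probability at most $\sum_{p\ge\Lambda^{1/6}}e^{-p^3}<\frac14$,
property~(I$_p$) holds for all these~$p$. Theorem~\ref{t2.3} now
gives~\eqref{3.2} for $N\ge|k_0|$. For $A\le N<|k_0|$, it follows from
$|u_{k_0}(t)|\ge e^{-\Lambda}$.

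\smallskip
{\it Step~3}. Inequality~\eqref{3.1} implies that
$\rho\ge\frac14R^{-1/2-\e}$, and~\eqref{3.2} implies that
$\rho\le60A^{-1/2+4\e}$. Since~$\e$ is arbitrary, we obtain~(i).

Let $\xi=\|\sQ_Nu(t)\|^2$ and take $R=A=N^{2/5}$. On the exceptional
event of Step~1, we use the Cauchy--Schwarz inequality and the bound
$\E\,\xi^2\le C$ from Proposition~\ref{p4.2}. For large~$N$, this gives
$$
\exp(-N^{4/5+2\e})\le\E\,\xi\le\exp(-N^{4/5-\e}),
$$
which proves~(ii) and the upper bound in~(iii).

Finally, take $R=N^{2/5-3\e}$. The right-hand side of~\eqref{3.1} is
then at most $\exp(-N^{4/5+\e})$, so by~(ii)
$$
\IP\bigl\{\xi\ge\tfrac12\E\,\xi\bigr\}\le C\exp(-cN^{4/5-6\e}).
$$
By the Paley--Zygmund inequality, the left-hand side is at least
$(\E\,\xi)^2/(4\,\E\,\xi^2)$. This gives the lower bound in~(iii).
\end{proof}

\section{Appendix}
\label{s4}
In this section, $d=2$.

\subsection{Analyticity in terms of the vorticity}
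\label{s4.1}
The following estimate is an adaptation of Kukavica's
argument~\cite{Kuk}.

\begin{proposition} \label{p4.1}
For any $\e\in(0,1)$ there are an even integer $\gamma>2$ and $C>0$
with the following property. Let $R\ge C$ and $r=R^{-1/2-\e}$. If
$$
\|\curl u(t_0)\|_\gamma\le R,\qquad
\sup_{0\le s\le r^2}\|\zeta(t_0+s)-\zeta(t_0)\|\le R,
$$
then $|u_k(t)|\le CR\,e^{-r|k|/2}$ for all~$k$ and
$t_0+r^2/2\le t\le t_0+r^2$.
\end{proposition}

\begin{proof}
We may assume that $t_0=0$ and $\zeta(0)=0$. Choose~$\gamma$ so that
$(1+2\e)(1-1/\gamma)\ge1+\e$. We derive an a priori estimate. To
justify it, one replaces the initial state and the transporting
velocity in the vorticity equation by their Fej\'er means. The
approximate solutions are entire, and the estimate is uniform.

For $|y|\le1/r$ and $t\le r^2$, write $g^y(t,x)=g(t,x+ity)$. The
function $f=\curl(u-\zeta)^y$ satisfies
$$
\p_tf+(u^y-iy)\cdot\nabla f-\nu\Delta f
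=(\nu\Delta-u^y\cdot\nabla)\curl\zeta^y.
$$
Let $Y(t)=R+\sup_y\|f(t)\|_\gamma$. The Calder\'on--Zygmund inequality
gives $\|\nabla u^y\|_\gamma\le CY$. Since
$\Imag u^y=\int_0^1(ty\cdot\nabla)\Real u^{sy}\,ds$, we have
$\|\Imag u^y\|_\gamma\le CrY$. By the Gagliardo--Nirenberg inequality,
$\|\Imag u^y\|_\infty\le Cr^{1-2/\gamma}Y$.

Multiply the equation by $\bar f|f|^{\gamma-2}$, integrate, and take the
real part. The divergence-free field $\Real u^y$ drops out, and the
viscous term controls $\nu\int|\nabla f|^2|f|^{\gamma-2}$. We obtain
$$
\frac d{dt}\|f\|_\gamma\le
C\bigl(r^{-1}+r^{1-2/\gamma}Y\bigr)^2\|f\|_\gamma+CRY.
$$
As long as $Y\le R^{1+\e}$, the right-hand side is at most $Cr^{-2}Y$,
by the choice of~$\gamma$. For large~$R$, Gronwall's inequality and
continuity give $Y\le CR$ on~$[0,r^2]$. It remains to take
$y=-k/(r|k|)$.
\end{proof}

\begin{proposition} \label{p4.2}
For any even $\gamma\ge2$ there is $\delta>0$ such that the solutions
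considered in Theorem~\ref{t3.4} satisfy
$\sup_{t\ge0}\E\exp(\delta\|\curl u(t)\|_\gamma^2)<\infty$.
\end{proposition}

\begin{proof}
For functions with zero mean,
$\int\omega^\gamma\le C\int|\nabla\omega|^2\omega^{\gamma-2}$. Indeed,
otherwise a normalised sequence $\omega_n|\omega_n|^{\gamma/2-1}$ would
converge in~$L^2$ to a non-zero constant, which is incompatible with
$\int\omega_n=0$. Hence It\^o's formula for
$\Xi=\|\curl u\|_\gamma^2$ gives
$$
d\Xi\le(C-c\,\Xi)\,dt+d\MM,\qquad d\langle\MM\rangle\le C\,\Xi\,dt,
$$
where~$\MM$ is a local martingale. For small~$\delta$ and a smooth
deterministic initial state, it follows that
$\E\,e^{\delta\Xi(t)}\le e^{-ct}e^{\delta\Xi(0)}+C$. For a stationary
measure~$\mu$, this implies that
$$
\int(e^{\delta\Xi}\wedge n)\,d\mu\le
\int\bigl((e^{-ct}e^{\delta\Xi}+C)\wedge n\bigr)\,d\mu .
$$
We let $t\to\infty$ and then $n\to\infty$.
\end{proof}

\subsection{Stretching near a hyperbolic point}
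\label{s4.2}
The next proof combines the stability of flows in the first
eigenspace, used by Marchioro~\cite{Mar}, with the growth of vorticity
gradients at a saddle, familiar for the Euler equations
(see Denisov~\cite{Den}).

\begin{proposition} \label{p4.3}
There is an absolute integer $N_0\ge2$ with the following property.
Let $E_0\supset\sP_{N_0}H$, $\e\in(0,\frac1{10})$, and $R_0\ge1$. If~$A$
is sufficiently large, then
$$
\IP\bigl\{\|\curl u(t)\|_\infty\le3A,\
\|\sQ_{A^{1/2-3\e}}u(t)\|\ge A^{-1}\bigr\}\ge\exp(-A^{2+3\e})
$$
for all $t\in[R_0^{-1},R_0]$ and all initial states with
$\|\curl u(0)\|_\infty\le R_0$.
\end{proposition}

\begin{proof}
We denote by~$C_0$ absolute constants; in particular, they do not
depend on~$N_0$. The constants~$C$ may depend on everything except~$A$,
$t$ and~$u(0)$. Let $U=(\sin x_2,\sin x_1)$. Then $LU=U$, $B(U)=0$, the
Lipschitz constant of~$U$ is~$1$, and $|\nabla\curl U(x)|\le|x|$.
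Define $U'\in H$ by $\curl U'=\sin N_0x_1$, and set
$$
K=A^{1/2+\e},\quad e^T=A^{1/2-2\e},\quad t_1=t-T/A,\quad
I=[t_1,t_1+1/A].
$$

{\it Step~1: change of measure}. Let $a(\tau)=A\min(1,\tau/t_1)$ and
$$
f(\tau)=\sP_1B(u)+(\dot a+\nu a)U+AK\,1_I(\tau)\,U'\in E_0.
$$
Let $\theta$ be the first time at which $\int_0^\tau\|f\|^2$ reaches
$A^{2+5\e/2}$. By Girsanov's theorem, there is a
probability~$\widetilde\IP$ under which
$\tilde\zeta=\zeta-\int_0^{\cdot\wedge\theta}f\,d\tau$ has on~$[0,t]$
the law of~$\zeta$. The second moment of its density is at most
$\exp(CA^{2+5\e/2})$. Hence, for any $\Gamma\in\FF_t$,
\begin{equation} \label{4.1}
\IP(\Gamma)\ge\widetilde\IP(\Gamma)^2\exp(-CA^{2+5\e/2}).
\end{equation}

Put $v=u-aU$ and $\omega=\curl v$. Up to time~$\theta$, we have
$d\sP_1v+\nu\sP_1v\,d\tau=\sP_1d\tilde\zeta$. The quantity
$\NN=\|u\|_V^2-\|u\|^2$ satisfies $\NN\ge\frac12\|\sQ_1v\|_V^2$ and is
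affected neither by~$B(u)$ nor by forces in~$\sP_1H$. It\^o's formula
gives
$$
d\sqrt{1+\NN}\le(C+AK\,1_I)\,d\tau+d\MM,\qquad
d\langle\MM\rangle\le C\,d\tau,
$$
where $\MM$ is a $\widetilde\IP$-martingale. Let~$\Gamma$ be the event
that $\|\tilde\zeta\|+|\MM|\le C$ on~$[0,t]$, with~$C$ so large that
$\widetilde\IP(\Gamma)\ge\frac12$. On~$\Gamma$, up to time~$\theta$ and
for large~$A$,
\begin{equation} \label{4.2}
\|\omega\|\le C\ \mbox{ on $[0,t_1]$},\qquad
\|\omega\|\le2K\ \mbox{ on $[t_1,t]$}.
\end{equation}
Since $B(U)=0$ and $\|v\|\le A$, we have
$\|\sP_1B(u)\|\le C_0A\|v\|$. It follows that
$\int_0^{t\wedge\theta}\|f\|^2\le CA^2+CAK^2T<A^{2+5\e/2}$, so
$\theta>t$ on~$\Gamma$. In view of~\eqref{4.1}, it remains to prove
the two required inequalities on~$\Gamma$.

\smallskip
{\it Step~2: pointwise bounds}. The function
$w=\omega-\curl\tilde\zeta$ satisfies
\begin{equation} \label{4.3}
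\p_\tau w+u\cdot\nabla w-\nu\Delta w=AK\,1_I\sin N_0x_1+g+g_1,
\end{equation}
where $g=\curl\sP_1B(u)-a\,v\cdot\nabla\curl U$ and
$g_1=(\nu\Delta-u\cdot\nabla)\curl\tilde\zeta$. We have
\begin{equation} \label{4.4}
|g|\le C_0A\|v\|_\infty,\quad
|g(x)-g(0)|\le C_0A\|v\|_\infty|x|,\quad
|g_1|\le C(A+\|v\|_\infty),
\end{equation}
and
$\|v\|_\infty\le C_0\|\omega\|_4\le C_0\|\omega\|^{1/2}\|\omega\|_\infty^{1/2}$.

By Nash's estimate~\cite{Nash}, the propagator of
$\p_\tau+u\cdot\nabla-\nu\Delta$ over a time~$1/A$ maps~$L^2$
to~$L^\infty$ with norm at most~$CA^{1/2}$, for any divergence-free
drift. We use this for $\tau\ge1/A$, and the maximum principle for the
source terms and for $\tau\le1/A$. For
$Y=\sup_{[0,t_1]}\|\omega\|_\infty$, we obtain
$Y\le CA^{1/2}+CY^{1/2}$. Hence
\begin{equation} \label{4.5}
\|w(t_1)\|_\infty\le CA^{1/2}=o(K).
\end{equation}

From now on we use the time $s=A(\tau-t_1)\in[0,T]$. By the maximum
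principle and~\eqref{4.2},
$$
\|\omega(s)\|_\infty\le2K+C_0K^{1/2}\int_0^s\|\omega\|_\infty^{1/2}\,ds'.
$$
Therefore
\begin{equation} \label{4.6}
\|\omega(s)\|_\infty\le C_0K(1+s)^2,\qquad
\|v(s)\|_\infty\le C_0K(1+s).
\end{equation}
In particular, $\|\curl u(t)\|_\infty\le3A$.

\smallskip
{\it Step~3: two trajectories approaching the saddle}. Let
$\xi'=-\sin\xi$, $\xi(0)=2/N_0$. Then $x^\pm(s)=\pm(\xi(s),-\xi(s))$
are trajectories of~$U$, and
$$
2e^{-s}\le N_0\xi(s)\le\min(2,4e^{-s}).
$$
In particular, $\sin N_0\xi\ge\frac23$ on~$[0,1]$. Let~$D^\pm$ be the
disc of radius~$A^{-1/2}$ centred at~$x^\pm(T)$. We freeze the
trajectory~$u$ and, for $x\in D^\pm$, consider the backward
characteristic
$$
X(s)=x-\int_s^T\bigl(U+A^{-1}v(s')\bigr)(X(s'))\,ds'
+\sqrt{2\nu/A}\;b(T-s),
$$
where $b$ is an auxiliary planar Brownian motion. Denote by~$\mathbf E$
the mean over~$b$. By Gronwall's inequality and~\eqref{4.6},
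$$
\mathbf E\sup_s|X(s)-x^\pm(s)|\le
Ce^T\bigl(A^{-1/2}T^{1/2}+A^{-1}KT^2\bigr)\le CA^{-\e}T^2.
$$
The Feynman--Kac formula for~\eqref{4.3} reads
$$
w(T,x)=\mathbf E\Bigl[w(0,X(0))+K\int_0^1\sin N_0X_1\,ds
+A^{-1}\int_0^T(g+g_1)(s,X(s))\,ds\Bigr].
$$
Set $\varkappa=A^{-1}\int_0^Tg(s,0)\,ds$. Using
\eqref{4.4}--\eqref{4.6}, we find that
$$
\pm\bigl(\omega(T,x)-\varkappa\bigr)\ge
\tfrac23K-C_0K\int_0^T(1+s)\xi(s)\,ds-o(K)\quad\mbox{for $x\in D^\pm$}.
$$
The integral is at most $8/N_0$. We fix~$N_0$ so that
$8C_0/N_0\le\frac1{10}$. Then, for large~$A$,
\begin{equation} \label{4.7}
\pm\bigl(\omega(T,x)-\varkappa\bigr)\ge K/2\quad\mbox{for $x\in D^\pm$}.
\end{equation}

\smallskip
{\it Step~4}. Let $n=A^{1/2-3\e}$, and let~$\omega'$ be obtained from
$\omega(T)$ by a smooth Fourier cut-off equal to~$1$ for $|k|\le n$ and
to~$0$ for $|k|\ge2n$. Then $\|\nabla\omega'\|_\infty\le CnKT^2$. The
diameter of $D^+\cup D^-$ is at most~$Ce^{-T}$, so the oscillation
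of~$\omega'$ on this set is~$o(K)$. Choose smooth functions
$\chi^\pm\ge0$ supported in~$D^\pm$, with integral~$1$ and
$\|\nabla\chi^\pm\|\le CA$. By~\eqref{4.7},
$$
K/2\le\int(\omega(T)-\omega')(\chi^+-\chi^-)\,dx\le CA\,\|\sQ_nu(t)\|.
$$
Thus $\|\sQ_nu(t)\|\ge A^{-1}$ on~$\Gamma$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKSS}
A.~Agrachev, S.~Kuksin, A.~Sarychev, A.~Shirikyan, On
finite-dimensional projections of distributions for solutions of
randomly forced 2D Navier--Stokes equations, {\it Ann. Inst.
H.~Poincar\'e Probab. Statist.} {\bf43} (2007).

\bibitem{AS}
A.~Agrachev, A.~Sarychev, Controllability of 2D Euler and
Navier--Stokes equations by degenerate forcing, {\it Comm. Math.
Phys.} {\bf265} (2006).

\bibitem{BFPRT}
C.~Bardos, U.~Frisch, W.~Pauls, S.~S.~Ray, E.~S.~Titi, Entire solutions
of hydrodynamical equations with exponential dissipation, {\it Comm.
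Math. Phys.} {\bf293} (2010).

\bibitem{BKL}
J.~Bricmont, A.~Kupiainen, R.~Lefevere, Probabilistic estimates for the
two-dimensional stochastic Navier--Stokes equations, {\it J.~Stat.
Phys.} {\bf100} (2000).

\bibitem{CW}
A.~Carbery, J.~Wright, Distributional and $L^q$ norm inequalities for
polynomials over convex bodies in~$\R^n$, {\it Math. Res. Lett.}
{\bf8} (2001).

\bibitem{Den}
S.~Denisov, Infinite superlinear growth of the gradient for the
two-dimensional Euler equation, {\it Discrete Contin. Dyn. Syst.}
{\bf23} (2009).

\bibitem{DT}
C.~R.~Doering, E.~S.~Titi, Exponential decay rate of the power spectrum
for solutions of the Navier--Stokes equations, {\it Phys. Fluids}
{\bf7} (1995).

\bibitem{FR}
F.~Flandoli, M.~Romito, Partial regularity for the stochastic
Navier--Stokes equations, {\it Trans. Amer. Math. Soc.} {\bf354} (2002).

\bibitem{FT}
C.~Foias, R.~Temam, Gevrey class regularity for the solutions of the
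Navier--Stokes equations, {\it J.~Funct. Anal.} {\bf87} (1989).

\bibitem{FM}
U.~Frisch, R.~Morf, Intermittency in nonlinear dynamics and
singularities at complex times, {\it Phys. Rev.~A} {\bf23} (1981).

\bibitem{HM06}
M.~Hairer, J.~C.~Mattingly, Ergodicity of the 2D Navier--Stokes
equations with degenerate stochastic forcing, {\it Ann. of Math.}
{\bf164} (2006).

\bibitem{HM11}
M.~Hairer, J.~C.~Mattingly, A theory of hypoellipticity and unique
ergodicity for semilinear stochastic PDEs, {\it Electron. J.~Probab.}
{\bf16} (2011).

\bibitem{Hay}
W.~K.~Hayman, The local growth of power series: a survey of the
Wiman--Valiron method, {\it Canad. Math. Bull.} {\bf17} (1974).

\bibitem{Kr59}
R.~H.~Kraichnan, The structure of isotropic turbulence at very high
Reynolds numbers, {\it J.~Fluid Mech.} {\bf5} (1959).

\bibitem{Kr67}
R.~H.~Kraichnan, Intermittency in the very small scales of turbulence,
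{\it Phys. Fluids} {\bf10} (1967).

\bibitem{Kuk}
I.~Kukavica, On the dissipative scale for the Navier--Stokes equation,
{\it Indiana Univ. Math.~J.} {\bf47} (1998).

\bibitem{KS}
S.~Kusuoka, D.~Stroock, Applications of the Malliavin calculus,~II,
{\it J.~Fac. Sci. Univ. Tokyo Sect. IA Math.} {\bf32} (1985).

\bibitem{LS}
D.~Li, Ya.~G.~Sinai, Blow ups of complex solutions of the 3D
Navier--Stokes system and renormalization group method, {\it J.~Eur.
Math. Soc.} {\bf10} (2008).

\bibitem{Mar}
C.~Marchioro, An example of absence of turbulence for any Reynolds
number, {\it Comm. Math. Phys.} {\bf105} (1986).

\bibitem{Mat}
J.~C.~Mattingly, The dissipative scale of the stochastics Navier--Stokes
equation: regularization and analyticity, {\it J.~Stat. Phys.}
{\bf108} (2002).

\bibitem{MP}
J.~C.~Mattingly, \'E.~Pardoux, Malliavin calculus for the stochastic 2D
Navier--Stokes equation, {\it Comm. Pure Appl. Math.} {\bf59} (2006).

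\bibitem{Nash}
J.~Nash, Continuity of solutions of parabolic and elliptic equations,
{\it Amer. J.~Math.} {\bf80} (1958).

\bibitem{Pao}
Y.-H.~Pao, Structure of turbulent velocity and scalar fields at large
wavenumbers, {\it Phys. Fluids} {\bf8} (1965).

\bibitem{PS}
P.~Pol\'a\v cik, V.~\v Sver\'ak, Zeros of complex caloric functions and
singularities of complex viscous Burgers equation, {\it J.~Reine Angew.
Math.} {\bf616} (2008).

\bibitem{Rom}
M.~Romito, Ergodicity of the finite dimensional approximation of the 3D
Navier--Stokes equations forced by a degenerate noise, {\it J.~Stat.
Phys.} {\bf114} (2004).

\bibitem{Shi}
A.~Shirikyan, Analyticity of solutions of randomly perturbed
two-dimensional Navier--Stokes equations, {\it Russian Math. Surveys}
{\bf57} (2002).

\bibitem{Tow}
A.~A.~Townsend, On the fine-scale structure of turbulence, {\it Proc.
Roy. Soc. London Ser.~A} {\bf208} (1951).

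\bibitem{Wit}
H.~Wittich, {\it Neuere Untersuchungen \"uber eindeutige analytische
Funktionen}, Springer, 1955.

\end{thebibliography}
\end{document}
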